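\documentclass[reqno,11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathsf{X}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\RCD}{\mathsf{RCD}}
\renewcommand{\d}{\mathsf{d}}
\newcommand{\de}{\,\mathrm{d}}
\newcommand{\h}{\mathsf{h}}
\newcommand{\sfP}{\mathsf{P}}
\newcommand{\Ho}{\mathrm{H}}
\newcommand{\cR}{\mathfrak{R}}
\newcommand{\Mean}{\mathbb{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\nor}[1]{\|#1\|}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\onabla}{\overline{\nabla}}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\Re}{\operatorname{Re}}
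\renewcommand{\Im}{\operatorname{Im}}

\title{On the best constants for Riesz transforms on $\RCD(K,\infty)$ spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 42B20. Secondary 53C21, 46E36.}
\keywords{Riesz transforms; Metric measure spaces; Obstacle problem; Bellman function.}

\begin{document}

\begin{abstract}
For $1<p<\infty$, we show that the Riesz transform of an $\RCD(K,\infty)$ space has $L^p$-norm at most $p^*-1$, where $p^*=\max\{p,p/(p-1)\}$. For $p\le2$ the Laplacian need not be shifted, and the constant is then optimal for every $K<0$. As $p\to\infty$ we improve the bound to $(2/\pi+o(1))p$, where $2/\pi$ is optimal. We also rule out the natural candidate $\cot(\pi/2p^*)$ for the exact constant: for every $p\ne2$, the vector Riesz transform of the Euclidean plane has a strictly larger norm. This disproves the conjectured value of the best constant in Stein's inequality.
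\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper is about the size of the constants in the Riesz transform inequalities on an $\RCD(K,\infty)$ space $(\X,\mathbf d,\mm)$. Put $K_-=\max\{0,-K\}$ and $p^*=\max\{p,p/(p-1)\}$. Carbonaro, Tamanini and Trevisan \cite[Theorem 1.1]{CTT} proved the two inequalities below for $a=K_-$, with $16p^*$ in place of $p^*-1$. Our first result lowers the constant and, for half of the exponents, removes the shift.

\begin{theorem}\label{thm:main}
Let $(\X,\mathbf d,\mm)$ be an $\RCD(K,\infty)$ space, $p\in(1,\infty)$, $a\ge0$ and $f\in W^{1,2}(\X)$. Then
\begin{align}
\nor{\d f}_p&\le(p^*-1)\nor{\sqrt{a-\Delta}\,f}_p&&\text{if $p\le2$ or $a\ge K_-$,}\label{eq:direct}\\
\nor{\sqrt{a-\Delta}\,f}_p&\le\sqrt a\nor{f}_p+(p^*-1)\nor{\d f}_p&&\text{if $p\ge2$ or $a\ge K_-$,}\label{eq:reverse}
\end{align}
where the term $\sqrt a\nor f_p$ is omitted if $a=0$. For every $K<0$ there is an $\RCD(K,\infty)$ space on which, for $a=0$, the constant $p^*-1$ is optimal in \eqref{eq:direct} for all $p\le2$ and in \eqref{eq:reverse} for all $p\ge2$.
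\end{theorem}

On the real line the best constant is $\cot(\pi/2p^*)$, by a theorem of Pichorides \cite{Pic}. It grows like $2p/\pi$ as $p\to\infty$, and we show that no $\RCD$ space does worse to leading order.

\begin{theorem}\label{thm:large}
There is a universal constant $C$ such that, on every $\RCD(K,\infty)$ space, for $a\ge K_-$, $p\in[2,\infty)$ and $f\in W^{1,2}(\X)$,
\[
\nor{\d f}_p\le\Big(\frac2\pi\,p+C\sqrt{p\log p}\Big)\nor{\sqrt{a-\Delta}\,f}_p .
\]
\end{theorem}

One would like to reach $\cot(\pi/2p^*)$ itself. For $\X=\R^n$, that this is the best constant is a well-known conjecture, see \cite[Problem 6]{B10}, \cite[Section 1]{BO15} and \cite[Section 5]{B26}. It turns out to be false.

\begin{theorem}\label{thm:euclid}
Let $n\ge2$ and let $c_{p,n}$ be the norm of $\nabla(-\Delta)^{-1/2}:L^p(\R^n;\R)\to L^p(\R^n;\R^n)$. Then
\[
c_{p,n}>\cot\frac{\pi}{2p^*}\quad\text{for every $p\in(1,\infty)\setminus\{2\}$,}\qquad\text{and}\qquad
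\liminf_{p\to1^+}\,(p-1)\,c_{p,n}\ge\sqrt{\frac2\pi}.
\]
\end{theorem}

Since $(p-1)\cot(\pi/2p^*)\to2/\pi$ as $p\to1^+$, at that end the conjecture fails even asymptotically. The three theorems together give the following.

\begin{corollary}
Let $\mathsf C_p$ be the least constant such that $\nor{\d f}_p\le\mathsf C_p\nor{\sqrt{K_--\Delta}\,f}_p$ for all $K$, all $\RCD(K,\infty)$ spaces and all $f\in W^{1,2}(\X)$. Then
\[
\cot\frac\pi{2p^*}<\mathsf C_p\le p^*-1\quad(p\ne2),\qquad
\lim_{p\to\infty}\frac{\mathsf C_p}{p}=\frac2\pi,\qquad
\liminf_{p\to1^+}\,(p-1)\mathsf C_p\ge\sqrt{\frac2\pi}.
\]
\end{corollary}

\subsection{Related literature}

Dimension-free bounds under a lower bound on the Ricci curvature go back to Bakry \cite{Bak}. On weighted manifolds, Carbonaro and Dragi\v cevi\'c \cite{CD} obtained the constant $12(p^*-1)$. Martingale methods give $2(p^*-1)$ on $\R^n$ \cite{BW} and on Gauss space \cite{Arc}. To our knowledge, their extensions to manifolds, for which see \cite{Li,BO15}, do not go below that value. Boundedness on $\RCD(K,\infty)$ spaces was proved independently in \cite{CTT} and \cite{EXK}.

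Ouyang, Spector and Stockdale \cite{OSS} recently used an obstacle problem to prove that the vector Riesz transform on $\R^n$ is of weak type $(1,1)$ with constant $2$. Chen, Jiang, Li and Li \cite{CJLL} extended this to complete manifolds and to a class of Dirichlet spaces containing the $\RCD(K,\infty)$ spaces; see also \cite{Ou}. By Marcinkiewicz interpolation they obtain \eqref{eq:direct} for $a=0$ and $p\le2$, with some constant depending only on $p$. In that range, the contribution of Theorem~\ref{thm:main} is the optimal constant. For $p>2$, boundedness on manifolds under a gradient estimate weaker than non-negative curvature is proved in \cite{CDLY}, without an explicit constant.

On $\R^n$, each single component of the Riesz transform has norm $\cot(\pi/2p^*)$ \cite{IM,BW}, and its weak type $(1,1)$ norm is found in \cite{BHV}. For the full vector and $p>2$, good bounds come from the method of rotations \cite{IM}, and the asymptotic behaviour $2p/\pi$ is known \cite{B26}. We claim no new Euclidean upper bound for $p>2$. The point of Theorem~\ref{thm:large} is that no symmetry of the space is needed. For $p<2$, the bound $p^*-1$ appears to be new already on $\R^n$.

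\subsection{Comments on the proof technique}

Theorem~\ref{thm:main} rests on the obstacle decomposition of \cite{OSS,CJLL}, with two changes. We solve the obstacle problem also for $1$-forms, which by duality covers $p>2$. Moreover, instead of interpolating, we prove an integral inequality for Burkholder's weak type function. The passage from that function to the $L^p$ inequality is classical \cite{Bur,BM}. Integral inequalities for Burkholder's functions were recently obtained in connection with the Beurling--Ahlfors transform \cite{Gue,Aga}, whose norm is now known to be $p^*-1$. We have not compared those proofs with ours, and we claim novelty for the results on Riesz transforms rather than for this mechanism.

For Theorem~\ref{thm:large}, we write the Poisson extension of a $1$-form as a positive harmonic function times a bounded form, and show that the latter is parallel and divergence free up to lower order errors. What remains is a Jacobian of two scalar functions. We estimate it with a Bellman function that is a Legendre transform of the function $e^y\cos x$ from Zygmund's classical exponential estimate for conjugate functions. For dual Bellman functions in the martingale setting, see \cite{BO26}.

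For Theorem~\ref{thm:euclid} we adapt the quasiconvex envelope of the calculus of variations \cite{Dac}. If the conjecture were true, the envelope would coincide in a cone with the function of Pichorides \cite{Pic}, and a second variation excludes this. The estimate as $p\to1^+$ comes from the parabolic inequality that governs Davis' bounds for stopped Brownian motion \cite{Dav}.

\subsection{Further questions}

We do not determine $\mathsf C_p$ or $c_{p,n}$ for any $p\ne2$. Two more specific questions remain open as well.
\begin{enumerate}
\item Does $(p-1)\mathsf C_p$ converge as $p\to1^+$? Its limit points lie in $[\sqrt{2/\pi},1]$.
\item Is $\mathsf C_p=\sup_nc_{p,n}$, that is, are Euclidean spaces extremal?
\end{enumerate}

\subsection{Structure of the paper}

Section~\ref{sec:notation} collects the tools. Theorems~\ref{thm:main} and~\ref{thm:large} are proved in Sections~\ref{sec:main} and~\ref{sec:large}, except for the optimality statement. This is shown in Section~\ref{sec:bessel}, and Theorem~\ref{thm:euclid} is proved in Section~\ref{sec:euclid}.

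\section{Notation and basic facts}\label{sec:notation}

\subsection{$\RCD$ spaces}

We use the calculus of \cite{Gig}, with the notation of \cite{CTT}. Functions and forms are real, $\ang{\cdot,\cdot}$ is the pointwise scalar product and $(\cdot,\cdot)$ is the one of $L^2$. We write $\d^*$ for the adjoint of $\d:W^{1,2}(\X)\subset L^2(\X)\to L^2(T^*\X)$. Besides the chain and Leibniz rules, we need the following properties of an $\RCD(K,\infty)$ space.

The operator $-\Delta$ is associated with the form $\nor{\d f}_2^2$ on $W^{1,2}(\X)$. The semigroup $\h_t=e^{t\Delta}$ is symmetric and Markov, with $\h_t1=1$. The differential is local: $\d f=0$ a.e.\ on $\{f=0\}$. The Hodge Laplacian $\Delta_\Ho$ is associated with the closed form $\nor{\d\eta}_2^2+\nor{\d^*\eta}_2^2$ on $H^{1,2}_\Ho(T^*\X)\subset D(\d^*)$, and $\h_{\Ho,t}=e^{-t\Delta_\Ho}$ satisfies $\d\h_tf=\h_{\Ho,t}\d f$ for $f\in W^{1,2}(\X)$. For all this see \cite{AGS,AGMR,Gig}. Finally, for $\omega\in L^2(T^*\X)$, $f\in L^2(\X)$ and $t>0$, we have a.e.
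\begin{gather}
|\h_{\Ho,t}\omega|\le e^{-Kt}\h_t|\omega|,\label{eq:hsu}\\
2\Big(\int_0^te^{2Ks}\de s\Big)|\d\h_tf|^2\le\h_t(f^2).\label{eq:rp}
\end{gather}
The first is the Hess--Schrader--Uhlenbrock inequality, proved in this setting by Braun \cite{Bra}. The second is the reverse Poincar\'e inequality \cite{AGS,AGMR}.

If $\eta\in D(\d^*)$ is bounded, and $g$ is bounded and differs by a constant from an element of $W^{1,2}(\X)$, then testing with bounded Sobolev functions gives $g\eta\in D(\d^*)$ and
\begin{equation}\label{eq:leibniz}
\d^*(g\eta)=g\,\d^*\eta-\ang{\d g,\eta}.
\end{equation}

\begin{lemma}[locality of the codifferential]\label{lem:local}
If $\eta\in H^{1,2}_\Ho(T^*\X)$, then $\d^*\eta=0$ a.e.\ on $\{\eta=0\}$.
\end{lemma}

\begin{proof}
By \eqref{eq:hsu}, $t^{-1}(|\eta|-\h_t|\eta|,|\eta|)\le t^{-1}(\eta-e^{Kt}\h_{\Ho,t}\eta,\eta)$. The right-hand side stays bounded as $t\to0$, so $|\eta|\in W^{1,2}(\X)$. Let $g$ be Lipschitz with bounded support and put $\chi_k=(1-k|\eta|)_+$. Then
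\[
\Big|\int_\X g\chi_k\,\d^*\eta\de\mm\Big|=|(\d(g\chi_k),\eta)|\le\frac1k\nor{\d g}_1+\int_{\{0<|\eta|<1/k\}}|g|\,\big|\d|\eta|\big|\de\mm .
\]
Letting $k\to\infty$ we get $\int_{\{\eta=0\}}g\,\d^*\eta\de\mm=0$, and such $g$ are dense in $L^2(\X)$.
\end{proof}

\subsection{Poisson semigroups}

For $a\ge0$ set
\[
A=\sqrt{a-\Delta},\qquad\vec A=\sqrt{a+\Delta_\Ho},\qquad\sfP^a_t=e^{-tA},\qquad\vec\sfP^a_t=e^{-t\vec A},\qquad\sfP_t=\sfP^0_t .
\]
Then $D(A)=W^{1,2}(\X)$, $D(\vec A)=H^{1,2}_\Ho(T^*\X)$, and
\begin{equation}\label{eq:l2}
\nor{\d f}_2\le\nor{Af}_2,\qquad\nor{\d^*\eta}_2\le\nor{\vec A\eta}_2 .
\end{equation}
The Riesz transform $\cR:L^2(\X)\to L^2(T^*\X)$ is the contraction determined by $\cR Af=\d f$ and $\cR=0$ on $\ker A$.

By subordination, $\sfP^a_t=\int_0^\infty e^{-as}\h_s\,\nu_t(s)\de s$, and likewise on forms. Here
\[
\nu_t(s)=\frac{t}{2\sqrt\pi}\,s^{-3/2}e^{-t^2/4s}
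\]
is a probability density with $\int e^{-as}\nu_t\de s=e^{-t\sqrt a}$ and $\int(2s)^{-1}\nu_t\de s=t^{-2}$. Hence $\nor{\sfP^a_tf}_p\le e^{-t\sqrt a}\nor f_p$ for $1\le p\le\infty$, and
\begin{equation}\label{eq:comm}
\d\sfP^a_t=\vec\sfP^a_t\d\ \text{ on }W^{1,2}(\X),\qquad\d^*\vec\sfP^a_t=\sfP^a_t\d^*\ \text{ on }D(\d^*),
\end{equation}
the second identity being dual to the first. If $a\ge K_-$, then \eqref{eq:rp} gives $e^{-as}|\d\h_sf|\le(2s)^{-1/2}\h_s(f^2)^{1/2}$. With \eqref{eq:hsu} and the Cauchy--Schwarz inequality, this yields
\begin{equation}\label{eq:dom}
|\sfP^a_tf|\le\sfP_t|f|,\qquad|\vec\sfP^a_t\omega|\le\sfP_t|\omega|,\qquad t^2|\d\sfP^a_tf|^2\le\sfP_t(f^2)\qquad(a\ge K_-).
\end{equation}
Since $\nu_{3t}\le3\nu_t$, we also have
\begin{equation}\label{eq:harnack}
\sfP_{3t}g\le3\,\sfP_tg\qquad\text{for $g\ge0$.}
\end{equation}

\subsection{Burkholder's function}

Let $\psi(x)=x^2$ for $0\le x\le1$ and $\psi(x)=2x-1$ for $x\ge1$. This function is $2$-Lipschitz and $\psi(x)\le x^2$. For $x,y\ge0$ define
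\[
U(x,y)=\min\{y,(1-x)_+\}^2-\psi(x)=\begin{cases}y^2-x^2&\text{if }x+y\le1,\\1-2x&\text{if }x+y>1.\end{cases}
\]
Directly from the definition,
\begin{equation}\label{eq:U}
-\psi(x)\le U(x,y)\le\min\{1-2x,\ y^2-\psi(x)\}.
\end{equation}
Let $1<p<2$. Splitting the integral at $\lambda=x+y$, one finds
\begin{equation}\label{eq:mellin}
\int_0^\infty\lambda^{p-1}U\Big(\frac x\lambda,\frac y\lambda\Big)\de\lambda=\frac2{p(2-p)}(x+y)^{p-1}\Big(y-\frac x{p-1}\Big),
\end{equation}
while $\int_0^\infty\lambda^{p-1}\psi(x/\lambda)\de\lambda$ is a finite multiple of $x^p$. We also use Burkholder's pointwise inequality \cite{Bur}, which for $1<p<2$ reads
\begin{equation}\label{eq:burk}
y^p-\Big(\frac x{p-1}\Big)^p\le p^{2-p}(x+y)^{p-1}\Big(y-\frac x{p-1}\Big).
\end{equation}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

Let each of $\mathcal M$, $\mathcal N$ be either $L^2(\X)$ or $L^2(T^*\X)$. Let $\Lambda$ be a non-negative self-adjoint operator on $\mathcal M$ such that
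\begin{equation}\label{eq:l1}
\nor{e^{-t\Lambda}v}_1\le\nor v_1\qquad\text{for all $v\in\mathcal M$, $t>0$,}
\end{equation}
and fix $\delta>0$. The inequalities of Theorem~\ref{thm:main} come from the next two propositions.

\begin{proposition}[obstacle decomposition]\label{prop:obstacle}
Every $f\in\mathcal M$ can be written as $f=\mu+(\Lambda+\delta)v$ with $\mu\in\mathcal M$ and $v\in D(\Lambda)$, in such a way that $|\mu|\le1$, the set $\Omega=\{v\ne0\}$ has finite measure, $\mu=v/|v|$ on $\Omega$, and
\begin{equation}\label{eq:kato}
\int_{\X\setminus\Omega}|f-\mu|\de\mm\le\int_\Omega(|f|-1)\de\mm .
\end{equation}
\end{proposition}

\begin{proposition}[Burkholder inequality]\label{prop:burk}
Let $\mathsf D:D(\Lambda)\to\mathcal N$ be linear. Assume that $\nor{\mathsf Dv}_2\le\nor{\Lambda v}_2$ and that $\mathsf Dv=0$ a.e.\ on $\{v=0\}$, for every $v\in D(\Lambda)$. Then $T=\mathsf D(\Lambda+\delta)^{-1}$ satisfies
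\[
\nor{Tf}_p\le\frac1{p-1}\nor f_p\qquad\text{for $1<p\le2$ and $f\in\mathcal M$.}
\]
\end{proposition}

We first deduce the theorem, and then prove the propositions.

\begin{proof}[Proof of \eqref{eq:direct} and \eqref{eq:reverse}]
Let $T_\delta=\d(A+\delta)^{-1}$. We claim that
\begin{equation}\label{eq:Tdelta}
\nor{T_\delta g}_p\le(p^*-1)\nor g_p\qquad\text{for $g\in L^2(\X)$, if $p\le2$ or $a\ge K_-$.}
\end{equation}
For $p\le2$ this is Proposition~\ref{prop:burk} with $\Lambda=A$ and $\mathsf D=\d$. If $a\ge K_-$, the proposition also applies with $\Lambda=\vec A$ and $\mathsf D=\d^*$, by \eqref{eq:l2}, \eqref{eq:dom} and Lemma~\ref{lem:local}. Integrating \eqref{eq:comm} against $e^{-\delta t}\de t$ shows that $\d^*(\vec A+\delta)^{-1}$ is the adjoint of $T_\delta$. So the case $p>2$ follows by duality.

For $f\in W^{1,2}(\X)$ we have $T_\delta Af=\d f-\delta T_\delta f\to\d f$ in $L^2$ as $\delta\to0$. Thus \eqref{eq:Tdelta} and Fatou's lemma give \eqref{eq:direct}.

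For \eqref{eq:reverse}, let $q=p/(p-1)$, take $g\in L^2(\X)$ with $\nor g_q\le1$, and put $u=(A+\delta)^{-1}g$. Then $\nor u_q\le(\sqrt a+\delta)^{-1}$ and $\nor{Au}_2\le\nor g_2$. Moreover $\nor{\d u}_q\le p^*-1$, by \eqref{eq:Tdelta} with exponent $q$. Therefore
\[
(Af,g)=a(f,u)+(\d f,\d u)+\delta(f,Au)\le\sqrt a\nor f_p+(p^*-1)\nor{\d f}_p+\delta\nor f_2\nor g_2 .
\]
Let $\delta\to0$ and take the supremum over $g$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:obstacle}]
For $t>0$ let $\Lambda_t=t^{-1}(1-e^{-t\Lambda})+\delta$, a bounded operator with $\Lambda_t\ge\delta$. The functional $\frac12(\Lambda_tv,v)-(f,v)+\nor v_1$ is convex, coercive and lower semicontinuous on $\mathcal M$, so it has a minimizer $v_t$. Then $\mu_t=f-\Lambda_tv_t$ is a subgradient of $\nor\cdot_1$ at $v_t$, which means that
\[
|\mu_t|\le1\qquad\text{and}\qquad(\mu_t,v_t)=\nor{v_t}_1 .
\]
By \eqref{eq:l1} it follows that $(\mu_t,\Lambda_tv_t)\ge0$. Pairing $f=\mu_t+\Lambda_tv_t$ with $\mu_t$ and with $v_t$, we get $\nor{\mu_t}_2\le\nor f_2$ and $\delta\nor{v_t}_2\le\nor f_2$. Hence $\mu_t\rightharpoonup\mu$ and $v_t\rightharpoonup v$ along a sequence $t\to0$, with $|\mu|\le1$. Testing with elements of $D(\Lambda)$ shows that $v\in D(\Lambda)$ and $w:=(\Lambda+\delta)v=f-\mu$.

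Since $(\Lambda_t(v_t-v),v_t-v)\ge0$ and $\Lambda_tv\to w$ strongly,
\[
\nor{v_t}_1=(f,v_t)-(\Lambda_tv_t,v_t)\le(f,v_t)-2(\Lambda_tv,v_t)+(\Lambda_tv,v)\longrightarrow(\mu,v).
\]
So $\nor v_1\le(\mu,v)<\infty$, which forces $\mu=v/|v|$ on $\Omega$. In particular $\mm(\Omega)\le\nor\mu_2^2<\infty$.

To prove \eqref{eq:kato}, let $E\subset\{w\ne0\}\setminus\Omega$ have finite measure and put $\zeta=\one_\Omega\mu-\one_Ew/|w|\in\mathcal M$. Then $|\zeta|\le1$ and $(\zeta,v)=\nor v_1$, so that \eqref{eq:l1} gives
\[
(\zeta,w)=\lim_{t\to0}t^{-1}\big(\zeta,v-e^{-t(\Lambda+\delta)}v\big)\ge0 .
\]
This says that $\int_E|w|\de\mm\le\int_\Omega\ang{\mu,f-\mu}\de\mm\le\int_\Omega(|f|-1)\de\mm$. Take the supremum over $E$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:burk}]
The operator $T$ is an $L^2$-contraction, so we may assume $p<2$ and $\nor f_p<\infty$. Decompose $f$ as in Proposition~\ref{prop:obstacle}. Outside $\Omega$ we have $Tf=T\mu+\mathsf Dv=T\mu$, hence
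\[
\int_{\X\setminus\Omega}|Tf|^2\de\mm\le\nor\mu_2^2=\mm(\Omega)+\int_{\X\setminus\Omega}\psi(|\mu|)\de\mm .
\]
We use the first upper bound in \eqref{eq:U} on $\Omega$ and the second one outside $\Omega$:
\begin{align*}
\int_\X U(|f|,|Tf|)\de\mm&\le\int_\Omega(2-2|f|)\de\mm+\int_{\X\setminus\Omega}\big(\psi(|\mu|)-\psi(|f|)\big)\de\mm\\
&\le-2\int_\Omega(|f|-1)\de\mm+2\int_{\X\setminus\Omega}|f-\mu|\de\mm\le0,
\end{align*}
by \eqref{eq:kato}. Apply this to $f/\lambda$ and integrate against $\lambda^{p-1}\de\lambda$. The integrand is bounded below by $-\lambda^{p-1}\psi(|f|/\lambda)$, which is integrable on $(0,\infty)\times\X$, so the order of integration can be exchanged. By \eqref{eq:mellin} and \eqref{eq:burk} we obtain $\int_\X(|Tf|^p-(p-1)^{-p}|f|^p)\de\mm\le0$.
\end{proof}

\begin{remark}
The proof of \eqref{eq:direct} for $p\le2$, and of \eqref{eq:reverse} for $p\ge2$, uses only the sub-Markov property and the locality of $\d$. It therefore applies to every infinitesimally Hilbertian space and to every complete Riemannian manifold.
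\end{remark}

\section{Proof of Theorem~\ref{thm:large}}\label{sec:large}

In this section $a\ge K_-$, and $C$ denotes universal constants. The theorem reduces to an estimate for bounded data.

\begin{proposition}[restricted estimate]\label{prop:restricted}
Let $0<\mm(F)\le\mm(E)<\infty$ and $L=2+\log(\mm(E)/\mm(F))$. If the function $f$ and the $1$-form $\omega$ satisfy $|f|\le\one_E$ and $|\omega|\le\one_F$, then
\[
|(\cR f,\omega)|\le\Big(\frac2\pi L+C\sqrt{L\log L}\Big)\mm(F).
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:large}]
By Theorem~\ref{thm:main} we may assume $p\ge3$. Considering $L\le p$ and $L\ge p$ separately, we see that $\sqrt{L\log L}\le(1+L/p)\sqrt{p\log p}$. Put $\alpha=C\sqrt{p\log p}$ with $C$ large enough, $\kappa=2/\pi+\alpha/p$, and
\[
k(x,y)=\kappa/x\quad\text{for }0<y<x,\qquad k(x,y)=(xy)^{-1/2}\quad\text{for }0<x\le y .
\]
For all sets $E$, $F$ of finite measure and all $|f|\le\one_E$, $|\omega|\le\one_F$, we then have
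\begin{equation}\label{eq:calderon}
|(\cR f,\omega)|\le\alpha\min\{\mm(E),\mm(F)\}+\int_0^{\mm(E)}\!\!\int_0^{\mm(F)}k(x,y)\de y\de x .
\end{equation}
Indeed, if $\mm(F)\le\mm(E)$, the double integral is at least $\kappa\,\mm(F)\log(\mm(E)/\mm(F))$ and Proposition~\ref{prop:restricted} applies. Otherwise it is at least $\sqrt{\mm(E)\mm(F)}-\mm(E)$, and we use that $\cR$ is an $L^2$-contraction.

Now let $f$ and $\omega$ be bounded and vanish outside a set of finite measure. Write $f=\int_0^\infty\one_{\{|f|>s\}}f/|f|\de s$, do the same for $\omega$, and apply \eqref{eq:calderon} to each pair of layers. With $f^*$, $\omega^*$ the decreasing rearrangements of $|f|$, $|\omega|$, we get
\[
|(\cR f,\omega)|\le\alpha\int_0^\infty f^*\omega^*\de x+\int_0^\infty\!\!\int_0^\infty k(x,y)f^*(x)\omega^*(y)\de x\de y .
\]
Substituting $x=sy$ and using H\"older's inequality, this is at most $\nor f_p\nor\omega_{p/(p-1)}$ times
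\[
\alpha+\int_0^\infty k(s,1)s^{-1/p}\de s\le\alpha+6+\kappa p=\frac2\pi p+2\alpha+6 .
\]
By truncation and duality, the same constant bounds $\cR$ on $L^2\cap L^p$ in the $L^p$-norm. Since $\d f=\cR Af$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:restricted}]
Multiplying $\mm$ by a constant, we assume $\mm(F)=1$, and we put $\eps=1/\mm(E)\le1$. Define
\[
f_t=\sfP^a_tf,\qquad\omega_t=\vec\sfP^a_t\omega,\qquad\rho_t=\eps+\sfP_t\one_F,\qquad e_t=\omega_t/\rho_t .
\]
Then $\eps\le\rho_t\le2$ and $\sfP_s\rho_t=\rho_{s+t}$. By \eqref{eq:dom},
\begin{equation}\label{eq:bounded}
|f_t|\le1,\qquad t|\d f_t|\le1,\qquad|e_t|\le1 .
\end{equation}
We often drop the subscript $t$. A dot denotes $\partial_t$, and $\onabla g=(\dot g,\d g)$. We also write
\[
\iint g=\int_0^\infty\!\!\int_\X g_t\de\mm\;t\de t,\qquad[g]=\Big(\iint|g|^2\Big)^{1/2}.
\]
The curves $f_t$, $\omega_t$, $\rho_t-\eps$ are bounded in $L^2\cap L^\infty$. As $L^2$-valued maps they are continuous on $[0,\infty)$ and smooth on $(0,\infty)$. Below we integrate smooth functions of these curves that vanish to second order at the origin. By dominated convergence, such integrals are continuous on $[0,\infty)$ and can be differentiated twice under the integral sign for $t>0$. We shall use that a continuous, bounded, convex function $\varphi\ge0$ on $[0,\infty)$ is non-increasing and satisfies $\int_0^\infty\varphi''(t)\,t\de t\le\varphi(0)$.

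\smallskip\emph{Step 1: scalar estimates.} For $0\le c<\pi/2$ consider, on $[-1,1]\times[\eps,2]$,
\[
\mathrm B(u,r)=r\log(r/\eps)-r+\eps-r\log\cos(cu)\ge0,
\]
which vanishes to second order at $(0,\eps)$. Let $\varphi(t)=\int_\X\mathrm B(f_t,\rho_t)\de\mm$. We have $\ddot f=(a-\Delta)f$, $\ddot\rho=-\Delta(\rho-\eps)$ and $u\,\partial_u\mathrm B\ge0$, as well as
\[
\partial^2_{rr}\mathrm B=1/r,\qquad\partial^2_{ur}\mathrm B=c\tan(cu),\qquad\partial^2_{uu}\mathrm B=c^2r(1+\tan^2(cu)).
\]
An integration by parts therefore gives
\[
\varphi''(t)\ge\int_\X\Big(\frac{|\xi|^2}\rho+c^2\rho|\onabla f|^2\Big)\de\mm,\qquad\text{where }\xi=(\xi_0,\xi_1)=\onabla\rho+c\rho\tan(cf)\onabla f .
\]
Moreover $\varphi(0)\le(1+\eps)\log(1+1/\eps)-1-2\log\cos c\le L-2\log\cos c$. Hence
\begin{equation}\label{eq:bellman}
\iint\Big(\frac{|\xi|^2}\rho+c^2\rho|\onabla f|^2\Big)\le L-2\log\cos c .
\end{equation}
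The choices $c=0$ and $c=1$ give
\begin{equation}\label{eq:energy}
[\onabla\rho/\sqrt\rho\,]^2\le L,\qquad[\sqrt\rho\,\onabla f]^2\le2L .
\end{equation}
Next, $|\dot\rho\,\d f-\dot f\,\d\rho|=|\xi_0\,\d f-\dot f\xi_1|\le|\xi||\onabla f|$, and the integrand in \eqref{eq:bellman} is at least $2c|\xi||\onabla f|$. Choosing $c=\frac\pi2\frac L{L+1}$, so that $\cos c\ge1/(L+1)$, we find
\begin{equation}\label{eq:jacobian}
2\iint|\dot\rho\,\d f-\dot f\,\d\rho|\le\frac2\pi L+C\log L .
\end{equation}

\smallskip\emph{Step 2: the form $e$ varies little.} Let $M(t)=\int_\X|\omega_t|^2/\rho_t\de\mm$, so that $M(t)\le\nor{\omega_t}_1\le1$. Since $\rho\dot e=\dot\omega-\dot\rho e$,
\[
M''(t)=2\int_\X\rho|\dot e|^2\de\mm+\int_\X\big(2\ang{e,\ddot\omega}-|e|^2\ddot\rho\big)\de\mm .
\]
The last integral is minus the right derivative at $s=0$ of
\[
s\mapsto\int_\X\frac{|e^{-as}\h_{\Ho,s}\omega_t|^2}{\h_s\rho_t}\de\mm .
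\]
By \eqref{eq:hsu} and Cauchy--Schwarz, the integrand here is at most $\h_s(|\omega_t|^2/\rho_t)$, so this function is largest at $s=0$. Thus $M''\ge2\int_\X\rho|\dot e|^2\de\mm$. Consequently $M$ is non-increasing and
\begin{equation}\label{eq:edot}
[\sqrt\rho\,\dot e]^2\le1/2 .
\end{equation}

For a parameter $N>1$ put $\tilde e_t=\vec\sfP^a_{(N-1)t}e_{Nt}$. By \eqref{eq:dom}, $|\tilde e_t|^2\le\sfP_{(N-1)t}|e_{Nt}|^2\le1$, whence $\int_\X\rho_t|\tilde e_t|^2\de\mm\le M(Nt)$. Also $(\omega_t,\tilde e_t)=M(Nt)$. Expanding the square, we get $\int_\X\rho_t|e_t-\tilde e_t|^2\de\mm\le M(t)-M(Nt)$. Frullani's integral then yields
\begin{equation}\label{eq:etilde}
[t^{-1}\sqrt\rho\,(e-\tilde e)]^2\le\int_0^\infty\big(M(t)-M(Nt)\big)\frac{\de t}t\le\log N .
\end{equation}

\smallskip\emph{Step 3: the divergence of $\tilde e$ is small.} By \eqref{eq:leibniz}, $e_t\in D(\d^*)$ and $\rho\,\d^*e=\d^*\omega+\ang{\d\rho,e}$. Thus, by \eqref{eq:energy},
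\begin{equation}\label{eq:Q}
Q:=[\sqrt\rho\,\d^*e]\le[\d^*\omega/\sqrt\rho\,]+\sqrt L .
\end{equation}
This is finite, because $\rho\ge\eps$ and $[\d^*\omega]\le[\vec A\omega]\le\nor{\omega_0}_2/2$. By \eqref{eq:comm}, $\d^*\tilde e_t=\sfP^a_{(N-1)t}\d^*e_{Nt}$, so that $\int_\X\rho_t|\d^*\tilde e_t|^2\de\mm\le\int_\X\rho_{Nt}|\d^*e_{Nt}|^2\de\mm$. A change of variable gives
\begin{equation}\label{eq:div}
[\sqrt\rho\,\d^*\tilde e]\le Q/N .
\end{equation}
To bound $Q$, note that \eqref{eq:leibniz} gives, for every $g\in W^{1,2}(\X)$,
\begin{equation}\label{eq:parts}
(\d g,\omega_t)=\int_\X\Big(\rho_t\ang{\d g,e_t-\tilde e_t}+g\rho_t\,\d^*\tilde e_t-g\ang{\d\rho_t,\tilde e_t}\Big)\de\mm .
\end{equation}
Take $g=\sfP^a_tg_0$, where $\int_\X\rho_{2t}g_0^2\de\mm\le1$. The left-hand side equals $(g_0,\d^*\omega_{2t})$, and \eqref{eq:dom} gives $\nor{\sqrt{\rho_t}\,g}_2\le1$ and $\nor{\sqrt{\rho_t}\,\d g}_2\le1/t$. Taking the supremum over $g_0$,
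\[
\nor{\d^*\omega_{2t}/\sqrt{\rho_{2t}}}_2\le t^{-1}\nor{\sqrt{\rho_t}(e_t-\tilde e_t)}_2+\nor{\sqrt{\rho_t}\,\d^*\tilde e_t}_2+\nor{\d\rho_t/\sqrt{\rho_t}}_2 .
\]
We choose $N=4$ and take norms in $L^2(t\de t)$, obtaining
\[
\tfrac12[\d^*\omega/\sqrt\rho\,]\le\sqrt{\log4}+Q/4+\sqrt L\le Q/4+2\sqrt L .
\]
Together with \eqref{eq:Q}, this gives $Q\le10\sqrt L$. Note that $Q$ does not depend on $N$.

\smallskip\emph{Step 4: conclusion.} By \eqref{eq:comm}, $(\d f_s,\omega_t)$ depends only on $s+t$, and
\[
(\d\dot f_t,\omega_t)=(\d f_t,\dot\omega_t)=-(\cR A^2e^{-2tA}f_0,\omega_0).
\]
Since $4\int_0^\infty A^2e^{-2tA}\,t\de t$ is the projection onto $(\ker A)^\perp$, we get
\[
-\tfrac12(\cR f_0,\omega_0)=\int_0^\infty\Big((\d f_t,\dot\omega_t)+(\d\dot f_t,\omega_t)\Big)\,t\de t .
\]
In the first term we write $\dot\omega=\dot\rho e+\rho\dot e$. In the second we use \eqref{eq:parts} with $g=\dot f_t$, now taking $N=L$. The right-hand side becomes
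\[
\iint\ang{\dot\rho\,\d f-\dot f\,\d\rho,\tilde e}+\iint\rho\ang{\d f,\dot e}+\iint\rho\dot f\,\d^*\tilde e+\iint\ang{\dot\rho\,\d f+\rho\,\d\dot f,e-\tilde e}.
\]
We bound the four terms in absolute value. The first is at most $L/\pi+C\log L$, by \eqref{eq:jacobian}. The second is at most $\sqrt L$, by \eqref{eq:energy} and \eqref{eq:edot}. The third is at most $\sqrt{2L}\,Q/L\le C$, by \eqref{eq:energy} and \eqref{eq:div}. By \eqref{eq:etilde}, the fourth is at most
\[
\sqrt{\log L}\,\Big([t\dot\rho\,\d f/\sqrt\rho\,]+[t\sqrt\rho\,\d\dot f]\Big).
\]
Here the first bracket is at most $\sqrt L$, by \eqref{eq:bounded} and \eqref{eq:energy}. For the second we write $\dot f_t=\sfP^a_{t/2}\dot f_{t/2}$, so that \eqref{eq:dom} and \eqref{eq:harnack} give
\[
t^2\int_\X\rho_t|\d\dot f_t|^2\de\mm\le4\int_\X\rho_{3t/2}\,\dot f_{t/2}^2\de\mm\le12\int_\X\rho_{t/2}\,\dot f_{t/2}^2\de\mm .
\]
Hence $[t\sqrt\rho\,\d\dot f]^2\le96L$ by \eqref{eq:energy}. Adding the four bounds completes the proof.
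\end{proof}

\section{Examples}

Throughout this section $a=0$.

\subsection{A Bessel operator}\label{sec:bessel}

We prove the optimality statement in Theorem~\ref{thm:main}. Let $\X=[1,\infty)$, with the Euclidean distance and the measure $\mm=x^{-1}\de x$. Since $(\log x)''\ge-1$, this weighted half-line is an $\RCD(-1,\infty)$ space \cite{Stu}. One has $|\d f|=|f'|$ and $\Delta f=f''-f'/x$, with the Neumann condition at $1$. Rescaling the distance makes the space $\RCD(K,\infty)$ for any given $K<0$, and it does not affect the inequalities with $a=0$.

Let $p\le2$ and assume that $\nor{\d g}_p\le c\nor{Ag}_p$ on $W^{1,2}(\X)$. For $f\in L^1\cap L^2$ take $g=\int_0^t\sfP_sf\de s$, so that $Ag=f-\sfP_tf$. As $\ker A=\{0\}$, we have $\sfP_tf\to0$ as $t\to\infty$ in $L^2$, and by interpolation in $L^p$. Hence $\nor{\cR f}_p\le c\nor f_p$.

Let $f$ be smooth and non-increasing, with bounded support, and let $u_k=(k^2-\Delta)^{-1}f$ for $k>0$. By the spectral theorem, $\cR f=\frac2\pi\int_0^\infty u_k'\de k$ as an improper integral in $L^2$. The function $v=u_k'/x\in L^2(x\de x)$ solves
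\[
k^2xv-(xv')'=f',\qquad v(1)=0 .
\]
Thus $v(x)=\int_1^\infty G_k(x,y)f'(y)\de y$, where the Green function $G_k$ is symmetric. In terms of modified Bessel functions, for $y\le x$,
\[
G_k(x,y)=K_0(kx)\Big(I_0(ky)-\frac{I_0(k)}{K_0(k)}K_0(ky)\Big)\ge K_0(kx)\Big(1-\frac{K_0(ky)}{K_0(k)}\Big)\ge0 ,
\]
because $I_0\ge1$ is increasing and $K_0$ is decreasing.

Take $f_N(x)=\phi(N^{-1}\log x)$, with $\phi$ smooth, non-increasing and of bounded support in $[0,\infty)$. The substitutions $x=e^{Ns}$, $y=e^{N\sigma}$, $k=z/x$ give
\[
|\cR f_N|(e^{Ns})\ge\frac2\pi\int_0^s\!\!\int_0^\infty K_0(z)\Big(1-\frac{K_0(ze^{-N(s-\sigma)})}{K_0(ze^{-Ns})}\Big)\de z\,|\phi'(\sigma)|\de\sigma .
\]
Recall that $\int_0^\infty K_0=\pi/2$ and that $K_0(z)\sim\log(1/z)$ as $z\to0$. So, as $N\to\infty$, the right-hand side tends to
\[
\int_0^s\frac\sigma s|\phi'(\sigma)|\de\sigma=\mathcal H\phi(s)-\phi(s),\qquad\text{where }\mathcal H\phi(s)=\frac1s\int_0^s\phi(\sigma)\de\sigma .
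\]
Since $\de\mm=N\de s$, Fatou's lemma gives $\nor{\mathcal H\phi-\phi}_p\le c\nor\phi_p$ in $L^p(0,\infty)$. Hence $\nor{\mathcal H\phi}_p\le(c+1)\nor\phi_p$. The constant $p/(p-1)$ in Hardy's inequality is optimal on this class of functions, as one sees by approximating $\min\{1,s^{-\beta}\}$ and letting $\beta\downarrow1/p$. We conclude that $c\ge1/(p-1)$.

Finally, let $p\ge2$ and assume that $\nor{Au}_p\le c\nor{\d u}_p$ on $W^{1,2}(\X)$. Every bounded form $\omega$ with bounded support equals $\d u$ for $u=-\int_x^\infty\omega\in W^{1,2}(\X)$. Therefore $(\d g,\omega)=(Ag,Au)\le c\nor{Ag}_{p/(p-1)}\nor\omega_p$. By the previous case, $c\ge p-1$. This completes the proof of Theorem~\ref{thm:main}.

\subsection{Euclidean spaces}\label{sec:euclid}

We now prove Theorem~\ref{thm:euclid}. Fix $p$ and $n\ge2$, and write $c=c_{p,n}$. Here $\cR$ is the Fourier multiplier with symbol $i\xi/|\xi|$.

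\subsubsection*{Setting}
Let $\mathcal T$ be the space of real-valued finite sums $g=\sum c_\xi e^{i\xi\cdot x}$ on $\R^2$, with arbitrary frequencies $\xi\in\R^2\setminus\{0\}$. The multiplier $\cR$ acts termwise on $\mathcal T$, and on smooth doubly periodic functions with zero mean. We put $Sg=(g,\cR g)$, a function with values in $\R\times\R^2$. Let $\Mean$ denote the mean value of an almost periodic function. The usual transference argument gives
\begin{equation}\label{eq:transfer}
\Mean|\cR g|^p\le c^p\,\Mean|g|^p\qquad\text{for $g\in\mathcal T$.}
\end{equation}
Indeed, regard $g$ as a function on $\R^n$, and let $\chi\neq0$ be a real Schwartz function with compactly supported Fourier transform. The symbol is smooth near the frequencies of $g$, so $\nor{\cR(\chi(\eps\,\cdot)g)-\chi(\eps\,\cdot)\cR g}_p=o(\eps^{-n/p})$ as $\eps\to0$. Since $\eps^n\int|\chi(\eps x)|^p\Psi(x)\de x\to\nor\chi_p^p\,\Mean\Psi$ for almost periodic $\Psi$, we obtain \eqref{eq:transfer}.

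For $z=(u,b)\in\R\times\R^2$ define
\[
W(z)=c^p|u|^p-|b|^p,\qquad V(z)=\inf_{g\in\mathcal T}\Mean\,W(z+Sg)\in[-\infty,\infty).
\]
The function $V$ is upper semicontinuous, positively homogeneous of degree $p$, and depends only on $u$ and $|b|$. Moreover $V\le W$, and $V(0)=0$ by \eqref{eq:transfer}. Let $\mathbf e_1=(1,0)$.

\begin{lemma}\label{lem:envelope}
The function $V$ is finite and continuous, and $(u,s)\mapsto V(u,s\mathbf e_1)$ is subharmonic. For every $z$ and every smooth, real, doubly periodic $f$ with zero mean,
\begin{equation}\label{eq:qc}
V(z)\le\Mean\,V(z+Sf).
\end{equation}
\end{lemma}

\begin{proof}
Suppose first that $f\in\mathcal T$ is doubly periodic, and put $Z=z+Sf$. Let $\Phi>V$ be continuous. By compactness, there are a finite Borel partition $(E_j)$ of the period torus and functions $g_j\in\mathcal T$ such that
\[
\Mean_yW(Z(x)+Sg_j(y))<\Phi(Z(x))\qquad\text{for $x\in E_j$.}
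\]
Let $\chi_j$ be real trigonometric polynomials on the torus. For large $N$, the function $f_N=f+\sum_j\chi_j\,g_j(N\cdot)$ belongs to $\mathcal T$. The symbol of $\cR$ is homogeneous of degree zero, so $Sf_N-Sf-\sum_j\chi_j\,(Sg_j)(N\cdot)\to0$ uniformly. Also, $\Mean_x\Psi(x,Nx)\to\Mean_x\Mean_y\Psi(x,y)$ for every almost periodic $\Psi$ on $\R^4$, as one checks on exponentials. Therefore
\[
V(z)\le\lim_{N\to\infty}\Mean\,W(z+Sf_N)=\Mean_x\Mean_yW\Big(Z(x)+\sum_j\chi_j(x)Sg_j(y)\Big).
\]
Letting $\chi_j\to\one_{E_j}$ in $L^p$ gives $V(z)\le\Mean\,\Phi(Z)$. Letting $\Phi$ decrease to $V$ gives \eqref{eq:qc} for this $f$.

For $f=r\sin x_1$ we have $\cR f=r\cos x_1\,\mathbf e_1$, so \eqref{eq:qc} is the sub-mean value inequality for $V(u,s\mathbf e_1)$. This function vanishes at the origin, hence it is subharmonic and locally integrable. In polar coordinates it has the form $r^ph(\theta)$, and
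\begin{equation}\label{eq:h}
h''+p^2h\ \text{ is a non-negative measure.}
\end{equation}
So $h$ agrees a.e.\ with a Lipschitz function. It does so everywhere, because subharmonic functions that agree a.e.\ are equal. Hence $V$ is finite and continuous. Now \eqref{eq:qc} extends to smooth $f$ by uniform convergence of Fourier series.
\end{proof}

\subsubsection*{The lower bound as $p\to1^+$}
Put $Y(u,s)=V(u,\sqrt s\,\mathbf e_1)$ for $s>0$. With $f=r\sin x_2$, inequality \eqref{eq:qc} reads
\[
Y(u,s)\le\Mean\,Y(u+r\sin x_2,\ s+r^2\cos^2x_2).
\]
Integrating against a non-negative test function and letting $r\to0$, we get $\partial^2_{uu}Y+2\partial_sY\ge0$ in the sense of distributions. By homogeneity $Y(u,s)=s^{p/2}y(u/\sqrt s)$, where $y$ is continuous with polynomial growth and
\[
y''-uy'+py\ge0,\qquad y(u)\le c^p|u|^p-1 .
\]
The function $\chi=u_+e^{-u^2/2}$ satisfies $\chi''+(u\chi)'+p\chi=\delta_0+(p-1)\chi$. Using it as a test function, after truncation and mollification, we find
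\[
0\le y(0)+(p-1)\int_0^\infty y(u)\,ue^{-u^2/2}\de u\le-p+(p-1)\,c^p\,2^{p/2}\,\Gamma(1+p/2).
\]
Thus
\[
c_{p,n}^p\ge\frac{2^{1-p/2}}{(p-1)\Gamma(p/2)},
\]
which proves the second assertion of Theorem~\ref{thm:euclid}.

\subsubsection*{The envelope under the conjecture}
We know from \cite{IM} that $c\ge\cot(\pi/2p^*)$. From now on we assume, for a contradiction, that equality holds and $p\ne2$.

In the $(u,s)$-plane, measure the angle $\theta$ from the positive $u$-axis if $p<2$, and from the positive $s$-axis if $p>2$. Write $V(u,s\mathbf e_1)=r^ph(\theta)$ and $W(u,s\mathbf e_1)=r^pw(\theta)$, and put $\theta_0=\pi/2p$. In both cases $w(\pm\theta_0)=0$. Moreover $w'(\theta_0)<0$ if $p<2$, and $w'(\theta_0)>0$ if $p>2$. By \eqref{eq:h} and $h\le w$,
\[
0\le\int_{(-\theta_0,\theta_0)}\cos(p\theta)\de(h''+p^2h)=p\big(h(\theta_0)+h(-\theta_0)\big)\le0 .
\]
Hence $h(\pm\theta_0)=0$ and $h''+p^2h=0$ on $(-\theta_0,\theta_0)$, so that $h=\gamma\cos(p\theta)$ there for some $\gamma\in\R$. Again by \eqref{eq:h} and $h\le w$, the one-sided derivatives satisfy
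\[
h'(\theta_0^-)\le h'(\theta_0^+)\le w'(\theta_0)\le h'(\theta_0^-).
\]
So $p\gamma=-w'(\theta_0)$. We have shown that
\begin{align}
V(u,b)&=\gamma\Re(u+i|b|)^p&&\text{for $|b|<u\tan\theta_0$, with $\gamma>0$,}&&\text{if $p<2$,}\label{eq:small}\\
V(u,b)&=\gamma\Re(|b|+iu)^p&&\text{for $|u|<|b|\tan\theta_0$, with $\gamma<0$,}&&\text{if $p>2$.}\label{eq:big}
\end{align}

\subsubsection*{The case $p<2$}
Take $z=(\cos\theta,\sin\theta\,\mathbf e_1)$ with $0<\theta<\theta_0$, and $f=r\sin x_2$. Expanding \eqref{eq:qc} to second order in $r$ by means of \eqref{eq:small}, we obtain
\[
(p-1)\cos((p-2)\theta)-\frac{\sin((p-1)\theta)}{\sin\theta}\ge0 .
\]
This is false, because $\sin((p-1)\theta)>(p-1)\sin\theta$ by strict concavity of the sine.

\subsubsection*{The case $p>2$}
Here we perturb a one-dimensional function for which \eqref{eq:qc} is an equality. Let $G$ and $F$ be holomorphic near the closed unit disc, with $G(0)=F(0)=1$ and $|\Im G|<\Re G\tan\theta_0$ on the closed disc. We evaluate them at $\zeta=e^{ix_1}$ and set $\phi(x_1)=\Re F$. For $\eps\ge0$, let $\Lambda_\eps$ be the multiplier $\sqrt{\eps^2+k^2}$ on Fourier series in $x_1$. For $\eps>0$ and small $\delta$ put
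\[
f=\Im G+\delta\,(\Lambda_\eps\phi)\cos(\eps x_2).
\]
This function is smooth and doubly periodic with zero mean, and
\[
\mathbf e_1+\cR f=\big(\Re G+\delta\phi'\cos(\eps x_2),\ -\delta\eps\phi\sin(\eps x_2)\big).
\]
Consequently
\[
Z:=|\mathbf e_1+\cR f|+if=G+\delta(\phi'+i\Lambda_\eps\phi)\cos(\eps x_2)+\frac{\delta^2\eps^2\phi^2\sin^2(\eps x_2)}{2\Re G}+O(\delta^3).
\]
For small $\delta$, \eqref{eq:qc} at $z=(0,\mathbf e_1)$ and \eqref{eq:big} give $\Re\Mean Z^p\le1=\Mean G^p$. The term of order $\delta$ in $Z^p$ has zero mean, so the term of order $\delta^2$ yields
\begin{equation}\label{eq:second}
\eps^2\,\Mean\Big(\frac{\Re(G^{p-1})}{\Re G}\phi^2\Big)+(p-1)\Re\Mean\Big(G^{p-2}(\phi'+i\Lambda_\eps\phi)^2\Big)\le0 .
\end{equation}
We now let $\eps\to0$. Put $\phi_1=\Lambda_0^{-1}(\phi-1)$, with zero mean. Since $\Mean\phi=1$, we have, uniformly in $x_1$,
\[
\phi'+i\Lambda_\eps\phi=i\big(\zeta F'+\eps+\tfrac12\eps^2\phi_1\big)+O(\eps^4).
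\]
By the mean value property, $\Mean\big(G^{p-2}(\zeta F'+\eps)^2\big)=\eps^2$. Dividing \eqref{eq:second} by $\eps^2$, we obtain in the limit
\begin{equation}\label{eq:stability}
\Mean\Big(\frac{\Re(G^{p-1})}{\Re G}(\Re F)^2\Big)\le(p-1)+(p-1)\,\Mean\big(\Re(G^{p-2}\zeta F')\,\phi_1\big).
\end{equation}

It remains to violate \eqref{eq:stability}. For $0<r<1$ and $\alpha,\beta>0$ let $G_\alpha=(1-r\zeta)^{-\alpha}$ and
\[
J(\alpha,\beta)=\Mean(\Re G_\alpha\,\Re G_\beta)=1+\frac12\sum_{k\ge1}\frac{\Gamma(\alpha+k)\Gamma(\beta+k)}{\Gamma(\alpha)\Gamma(\beta)\,k!^2}\,r^{2k}.
\]
Put $\sigma=1/p$ and $\sigma'=1-\sigma$, fix $\tau>0$, and choose $G=G_\sigma$ and $F=G_{\sigma+\tau}$. This $G$ is admissible, since $|\arg(1-r\zeta)|<\pi/2$.

We first bound the left-hand side of \eqref{eq:stability} from below. The identity $\cos^2x-\cos y\cos(2x-y)=\sin^2(x-y)$, applied to the arguments of $F$ and $G$, gives
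\[
\frac{(\Re F)^2}{\Re G}\ge\Re\frac{F^2}G=\Re G_{\sigma+2\tau}.
\]
As $G^{p-1}=G_{\sigma'}$ has positive real part, the left-hand side is at least $J(\sigma',\sigma+2\tau)$. For the right-hand side, we have
\[
(p-1)G^{p-2}F'=\kappa\,G'_{\sigma'+\tau},\qquad\text{where }\kappa=\frac{\sigma'(\sigma+\tau)}{\sigma(\sigma'+\tau)},
\]
and $\Re(\zeta G_\alpha')=\Lambda_0\Re G_\alpha$. Thus \eqref{eq:stability} implies
\[
J(\sigma',\sigma+2\tau)\le p-1+\kappa\big(J(\sigma'+\tau,\sigma+\tau)-1\big).
\]
In both series $\alpha+\beta=1+2\tau$, so the $k$-th coefficient is asymptotic to $k^{2\tau-1}/(\Gamma(\alpha)\Gamma(\beta))$. Divide by $\sum_kk^{2\tau-1}r^{2k}$, which tends to infinity as $r\to1$. In the limit,
\[
1\le\frac{\sigma'(\sigma+\tau)}{\sigma(\sigma'+\tau)}\cdot\frac{\Gamma(\sigma')\,\Gamma(\sigma+2\tau)}{\Gamma(\sigma'+\tau)\,\Gamma(\sigma+\tau)}\qquad\text{for every $\tau>0$.}
\]
The right-hand side equals $1$ at $\tau=0$, and its logarithmic derivative there is
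\[
\frac1\sigma-\frac1{\sigma'}+\frac{\Gamma'}\Gamma(\sigma)-\frac{\Gamma'}\Gamma(\sigma')=\frac{\Gamma'}\Gamma(1+\sigma)-\frac{\Gamma'}\Gamma(1+\sigma').
\]
This is negative, because $\sigma<\sigma'$ and $\log\Gamma$ is strictly convex. We have reached a contradiction for small $\tau$, and Theorem~\ref{thm:euclid} is proved.

\end{document}
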